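# Nonvanishing for nef anticanonical divisors and generalised pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every dimension, that a nef anti-log-canonical divisor on a projective klt pair has an effective multiple. We deduce this from numerical nonvanishing for nef generalised log canonical divisors, which we prove without assuming that the canonical class is pseudoeffective.

## 1. Results

Varieties are complex and projective, and pairs have rational coefficients. A class is *num-effective* if it is numerically equivalent to an effective divisor.

**Theorem A.** Let $(X,\Delta)$ be a klt pair with $-(K_X+\Delta)$ nef. Then $H^0(X,-m(K_X+\Delta))\ne0$ for some $m>0$.

**Theorem B.** Let $(X,B+\mathbf M)$ be a generalised log canonical pair with $K_X+B+\mathbf M_X$ nef. Then the pullback of $K_X+B+\mathbf M_X$ to a resolution is num-effective. If $X$ is $\mathbb Q$-factorial or has rational singularities, then $K_X+B+\mathbf M_X$ itself is num-effective.

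The preprint [O5] shows that generalised log canonical pairs with pseudoeffective adjoint divisor have minimal models. Combining it with Theorem B gives the following.

**Corollary C.** Theorem B holds with "pseudoeffective" in place of "nef".

This contains the Generalised Nonvanishing Conjecture of [LMPTX], a form of the numerical nonvanishing conjecture of Han and Liu [HL]. We also obtain the conjectures of Serrano and Campana–Peternell for klt pairs.

**Corollary D.** If $(X,\Delta)$ is klt of dimension $n$ and $L$ is a strictly nef Cartier divisor, then $K_X+\Delta+tL$ is ample for $t>2n$. In particular, if $-(K_X+\Delta)$ is strictly nef, it is ample.

Only Corollary C depends on any of the preprints [O1]–[O5].

### Previous results

- Han and Liu [HL] proved numerical nonvanishing for generalised surface pairs.
- Lazić, Matsumura, Peternell, Tsakanikas and Xie [LMPTX] proved num-effectivity of nef $-(K_X+\Delta)$ for log canonical threefolds that are $\mathbb Q$-factorial or have rational singularities.
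- Müller [Mü] proved Theorem A in dimension three. He also proved it when $-(K_X+\Delta)$ is semiample on the general fibre of the maximal rationally connected fibration.
- OpenAI proved Theorem A for smooth $X$ and $\Delta=0$ when $-K_X$ has a smooth semipositive metric [O3]. They also proved it for $\mathbb Q$-factorial pairs when a resolution has $\chi(\mathcal O)\neq0$ and the pulled-back divisor has a semipositive metric with locally bounded weights [O4]. Nef anticanonical bundles need not have such metrics [DPS].
- OpenAI proved log abundance [O1], which covers $\mathbf M=0$, and generalised abundance for klt pairs with $K_X+B$ pseudoeffective [O2]. If $-(K_X+B)$ is nef, that hypothesis forces $K_X+B\equiv0$.

Theorems A and B need no hypothesis on dimension, metrics or pseudoeffectivity of $K_X+B$.

### Method and credit

We start from the idea behind Liu's theorem on strictly nef anticanonical divisors of fourfolds [Liu, Theorem 4.3], which builds on [LP] and [Ou]. A Riemann–Roch count produces many sections of twisted cotangent tensors. Their determinant then violates an upper bound for cotangent subsheaves.

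Here the tensors are leading terms of sections along the diagonal of a $\mathbb P^1$-bundle over $X\times X$. This bundle, and the comparison of general jets with jets on the diagonal, come from [O1], where the comparison uses Frobenius. We replace Frobenius by a Wronskian and make all constants depend only on the dimension. This uniformity turns a difference of effective divisors into an effective divisor. Relative Wronskians then give an induction on dimension.

## 2. Conventions and tools

For divisor classes, $\alpha\le\beta$ means that $\beta-\alpha$ is pseudoeffective (psef). We say that $\alpha$ is *dominated* by $\beta$, and write $\alpha\preceq\beta$, if $\alpha\le C\beta$ for some $C>0$. *Movable* curve classes are those nonnegative on psef classes.

For a psef rational class $\Theta$, let $\Lambda(\Theta)$ be the real span of the rational classes $\alpha$ with $\pm\alpha\preceq\Theta$. The class $\Theta$ is interior to the psef cone of $\Lambda(\Theta)$, so rational classes are dense in that cone.

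A *fibration* $f:X\dashrightarrow Y$ is a dominant rational map with geometrically irreducible generic fibre. Its *fibre* $F$ is a smooth projective model of the geometric generic fibre, mapping to $X$. We regard $F$ as a complex variety via $\overline{\mathbb C(Y)}\simeq\mathbb C$. The numerical invariants used below agree with those of a very general closed fibre. For smooth $X$, the pullback $f^*$ is computed where $f$ is defined. We often suppress pullbacks by morphisms.

The *width* $w(D)$ is the supremum of $\operatorname{ord}_z(s)/k$ over nonzero $s\in H^0(kD)$, for $z$ very general; it is $0$ if there are no sections. We have $\operatorname{vol}(D)\le w(D)^{\dim}$. If $D'\le D$ and $D$ is big, then $w(D')\le w(D)$. Surjective pullback does not decrease width.

A psef class $\Theta$ is *thin* if $w(\Theta+tA)\to0$ as $t\downarrow0$, with $A$ ample. Thinness is preserved by birational pullback followed by adding an effective exceptional divisor. If $\Theta$ is thin and $D_k$ converges to a class dominated by $\Theta$, then $w(D_k)\to0$. In particular, divisors dominated by a thin class have $h^0\le1$.

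Besides standard material from [La], [Na] and [BCHM], we use the following results.

**(T1)** Let $X$ be smooth, $B$ an snc boundary and $N$ nef, with $K_X+B+N$ psef. Then $c_1(\mathcal S)\le K_X+B+N$ for every subsheaf $\mathcal S\subset\Omega_X$.

Indeed, by [CP], quotients of the orbifold cotangent sheaf of a log smooth pair with psef adjoint have psef determinant. Apply this after adding to $B$ a general member of $|N+\varepsilon A|_{\mathbb Q}$, and let $\varepsilon\to0$. We also use that maximal slopes for a movable class are additive under reflexive tensor products [GKP].

**(T2)** [BZ, Theorem 1.3] There is $c_n\in(0,1)$ with this property. If $X$ is smooth of dimension at most $n$, $B$ is reduced snc, $N$ is nef Cartier and $K_X+B+N$ is big, then $\operatorname{vol}(K_X+B+N)\ge c_n$.

**(T3)** Let $L$ be a big $\mathbb Q$-divisor on a smooth $n$-fold $X$. Fujita approximation and the orthogonality estimate of [BDPP] give a smooth model $\pi:X'\to X$ and an ample $\mathbb Q$-divisor $L'$ such that $\pi^*L-L'$ is effective and $\pi^*L\cdot L'^{n-1}\le2L'^n$. This *approximation* can be chosen over any field of definition of $(X,L)$. Put
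$$v=(L'^n)^{1/n}\le\operatorname{vol}(L)^{1/n},\qquad \gamma=\pi_*(L'^{n-1})/L'^n .$$
Thus $L\cdot\gamma\le2$.

If $D$ is a class on $X$, and $D'\le D$ is nef on a generically finite cover of $X'$, then Siu's inequality gives $D'\le n(D\cdot\gamma)L'$. Applying this to moving parts shows that, for psef $D$,
$$\operatorname{vol}(D)^{1/n}\le n(D\cdot\gamma)v,\qquad w(D)\le n(D\cdot\gamma)w(L').\tag{1}$$

**(T4)** [AI] Let $M$ be an ample $\mathbb Q$-divisor on an $m$-dimensional variety, and let $z$ be very general. Let $B_t(z)$ be the common zero locus of all $s\in H^0(kM)$, for all $k$, with $\operatorname{ord}_zs>kt$. Define the *successive minima*
$$\epsilon_i(M)=\inf\{t:\operatorname{codim}_zB_t(z)<i\}.$$
Then $\epsilon_1=w(M)$, $\epsilon_m$ is the Seshadri constant at $z$, and
$$\textstyle\prod\epsilon_i\le M^m\le m!\prod\epsilon_i .$$

**(T5)** Let $M$ be nef on a smooth variety $Y$ of dimension at most $m$. If $M\cdot\Gamma\ge2m$ for every curve $\Gamma$ through a very general point, then $K_Y+M$ is psef.

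Otherwise, for a small ample $A$, a $(K_Y+M+A)$-MMP ends with a Mori fibre space. That space is covered by curves with $(M+A)\cdot\Gamma<-K\cdot\Gamma\le2m$. By the negativity lemma, their strict transforms have no larger $(M+A)$-degree.

**Lemma 1.** Let $X$ be smooth, $N$ nef, and $\Theta=K_X+N$ psef and thin. Then only finitely many prime divisors are dominated by $\Theta$. If $q(X)=0$, their classes are linearly independent.

*Proof.* Let $n=\dim X$. Suppose $D$ is a sum of more than $\rho(X)+n$ distinct such primes. Line bundles in $\operatorname{Pic}^0$ have holomorphic connections. So each numerical relation among these primes is the residue of a form in $H^0(\Omega_X(D))$, and $h^0(\Omega_X(D))>n$.

The subsheaf $\mathcal G$ generated by these forms has more sections than its rank. By Cramer's rule, $h^0(\det\mathcal G)\ge2$. But $\det\mathcal G\le\Theta+nD\preceq\Theta$ by (T1), contradicting thinness.

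If $q(X)=0$, a numerical relation gives a pencil dominated by $\Theta$, which is again impossible. ∎

## 3. Wronskians and gaps

**Lemma 2.** Let $Z$ be smooth and $Z\dashrightarrow Y$ a fibration with tangent foliation $\mathcal F$. Let $s_1,\dots,s_R$ be rational sections of a line bundle $H$, independent over $\mathbb C(Y)$. Suppose that on a very general fibre no nonzero linear combination vanishes to order greater than $l$ at a very general point.

Then for some $p\le Rl$ there is a nonzero rational section $\mathrm{Wr}$ of $H^R\otimes(\mathcal F^*)^{\otimes p}$ with these properties.

1. A change of basis over $\mathbb C(Y)$ multiplies $\mathrm{Wr}$ by its determinant.
2. If all $s_i$ are regular along a prime divisor $D$, then so is $\mathrm{Wr}$, and $\operatorname{ord}_D\mathrm{Wr}\ge\sum\operatorname{ord}_Ds_i-p$.

The construction commutes with finite extensions of $\mathbb C(Y)$.

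*Proof.* Choose a frame of $H$ and a frame $\partial_1,\dots,\partial_e$ of $\mathcal F$. Put
$$U^j=\Big\{c\in\mathbb C(Z)^R:\sum c_i\partial^\alpha s_i=0\text{ for }|\alpha|<j\Big\}.$$
This filtration is independent of the frames, and $U^j=0$ for $j>l$. Derivatives of order $j$ give canonical injections of $U^j/U^{j+1}$ into the generic fibre of $S^j\mathcal F^*\otimes H$.

Let $\mathrm{Wr}$ be the tensor product of their top exterior powers, so that $p=\sum j\dim(U^j/U^{j+1})$. Property 1 holds because $\mathcal F$ kills $\mathbb C(Y)$. By block triangularity, the coordinates of $\mathrm{Wr}$ are constant multiples of determinants $\det(\partial^{\alpha_k}s_i)$ with $\sum|\alpha_k|=p$. Frames regular at the generic point of $D$ give property 2. ∎

Now let $M$ be ample on a variety $Z'$. Let $g:Z'\dashrightarrow Y$ be a fibration whose very general fibre has closure $W\subset Z'$, of dimension $0<e<\dim Z'$. Choose $Y$ smooth and mapping to the Hilbert scheme, so that the family of fibres $\bar g:\bar Z\to Y$, with $\bar Z\subset Z'\times Y$, is flat. Put
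$$M_Y=\bar g_*(M^{e+1})/(M^e\cdot W).$$
Restricting to curves in $Y$ shows that $M_Y$ is nef. For large divisible $k$, the sheaf $\mathcal E_k=\bar g_*\mathcal O(kM)$ is locally free, say of rank $R_k$. Asymptotic Riemann–Roch over curves gives
$$c_1(\mathcal E_k)/(kR_k)\longrightarrow M_Y/(e+1).\tag{2}$$

**Lemma 3.** Let $Z$ be smooth and birational to $Z'$, let $M_Z$ be the pullback of $M$, and let $\gamma$ be movable on $Z$. Suppose the foliation $\mathcal F$ of $g$ on $Z$ satisfies $\mu_{\max,\gamma}(\mathcal F^*)\le\theta$, where $\theta\ge0$. Then
$$g^*M_Y\cdot\gamma\le(e+1)\big(M_Z\cdot\gamma+\theta\,w(M|_W)\big).$$

*Proof.* Apply Lemma 2 to local bases of $\mathcal E_k$. Outside codimension two we obtain a nonzero map
$$g^*\det\mathcal E_k\to\mathcal O(kR_kM_Z)\otimes(\mathcal F^*)^{\otimes p},\qquad p\le kR_k\,w(M|_W).$$
Take slopes and use (2). ∎

Let $m=\dim Z'$. A *gap* for $M$ is an interval $[a,b]$ with $b\ge3a$ that contains no successive minimum and has exactly $e$ minima below it, where $0<e<m$. The next lemma uses the differentiation method of [EKL]; compare [HK], [AI] and [Ba]. In this section $C$ depends only on $m$.

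**Lemma 4.** A gap determines a fibration $Z'\dashrightarrow Y$ with $e$-dimensional fibres $W$ such that:

1. it is preserved by automorphisms of $(Z',M)$, and is defined over every field of definition of $(Z',M)$;
2. $w(M|_W)\le Ca$;
3. $M_Y\cdot\Gamma\ge b/2$ for every curve $\Gamma$ through a very general point of $Y$;
4. some effective $D\sim_{\mathbb Q}M$ has $\operatorname{mult}_WD\ge\epsilon_1/3$.

*Proof.* For very general $z$ we have $\dim_zB_t(z)=e$ when $a\le t\le b$. The sets $B_a(z)$ are the fibres of a closed subset of $Z'\times Z'$. Choose a component $\mathcal R$ that contains the diagonal and has relative dimension $e$. Monodromy permutes the components of $\mathcal R_z$ transitively, so they all contain $z$.

For $s\in H^0(kM)$ and $z'\in\mathcal R_z$ a smooth point of $Z'$, we claim
$$\operatorname{ord}_{z'}s\ge\operatorname{ord}_zs-ka.\tag{3}$$
Put $l=\operatorname{ord}_zs$. Jet maps have constant rank near $z$, so $s$ extends to a local family $s_u$ with $\operatorname{ord}_us_u\ge l$. Its $u$-derivatives of order less than $l-ka$ vanish at $u$ to order greater than $ka$. Hence they vanish on $\mathcal R$. Since $\mathcal R$ dominates the second factor, the $u$-directions generically span its normal space. So the family has multiplicity at least $l-ka$ along $\mathcal R$. Setting $u=z$ proves (3).

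Take $(z,z')\in\mathcal R$ very general, and let $W$ be the component of $\mathcal R_z$ through $z'$. It is a component of $B_{2a}(z)$, and the only one through $z'$. By (3), $B_a(z')\subset B_{2a}(z)$. Thus $\mathcal R_{z'}=W$, and this is the only component of $B_a(z')$ through $z'$. So the $\mathcal R_z$ are the fibres of a rational map to the Hilbert scheme. This intrinsic description, with Galois descent, proves 1.

Choose successively $D_1,\dots,D_{m-e}\sim_{\mathbb Q}M$ that meet properly near $z$ and have $\operatorname{mult}_zD_i>2\epsilon_i/3$. By (3), $\operatorname{mult}_WD_i\ge\epsilon_i/3$, which proves 4. Intersect them successively, discarding components that do not contain $W$. This gives
$$(M^e\cdot W)\prod_{i\le m-e}(\epsilon_i/3)\le M^m .$$
By (T4), $M^e\cdot W\le3^mm!\prod_{i>m-e}\epsilon_i$. Restricting sections gives $\epsilon_j(M|_W)\ge\epsilon_{m-e+j}$. So (T4) on $W$ yields $w(M|_W)\le3^mm!\,a$, proving 2.

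Finally, let $S$ be the $(e+1)$-dimensional family of fibres over the normalisation of $\Gamma$. Its image contains $z$, so it is not contained in $B_b(z)$. By (3), some section of some $kM$ is nonzero on $S$ and vanishes along $W$ to order at least $k(b-a)$. Hence $M^{e+1}\cdot S\ge(b-a)M^e\cdot W$, proving 3. ∎

**Lemma 5.** For the fibration of a gap, take $Z,M_Z,\gamma$ as in Lemma 3. Suppose that $M_Z$ and all subsheaves of $\Omega_Z$ have $\gamma$-degree at most $8$. If $b\le1$ and $b/a$ is large in terms of $m$, then the saturated conormal sheaf $\mathcal C\subset\Omega_Z$ satisfies $\deg_\gamma\mathcal C\ge-C/b$.

*Proof.* Put $h=-\deg_\gamma\mathcal C$; we may assume $h\ge0$. Subsheaves of $\mathcal F^*=(\Omega_Z/\mathcal C)^{**}$ have degree at most $8+h$. By Lemma 4 and (T5), $K_Y+(4m/b)M_Y$ is psef. Since $g^*K_Y\le c_1(\mathcal C)$, Lemmas 3 and 4 give
$$h\le\frac{4m^2}{b}\big(8+Ca(8+h)\big).$$
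When $4m^2Ca/b\le1/2$, this implies the assertion. ∎

## 4. Fibres with big adjoint divisor

In Sections 4 and 5, $X$ is smooth of dimension $n$, $N$ is nef Cartier, $K_X+\frac12N$ is psef, and $\Theta=K_X+N$. The letters $C,c$ denote positive constants depending only on $n$.

Let $L\ge\Theta$ be a big $\mathbb Q$-divisor, with $L',v,\gamma$ as in (T3). By (T1), subsheaves of $\Omega_X$ have $\gamma$-degree at most $2$.

**Lemma 6.** Consider a fibration of $X$ with fibre $F$ of dimension $0<e<n$ and saturated conormal sheaf $\mathcal C$. Let $W\subset X'$ be a very general fibre. Then
$$\operatorname{vol}(K_F+N)^{1/e}\le n(2-\deg_\gamma\mathcal C)\,w(L'|_W).$$

*Proof.* We may assume that $K_F+N$ is big. Put $K_{\mathcal F}=K_X-c_1(\mathcal C)$.

By weak semistable reduction [AK], a generically finite base change of the fibration has an equidimensional model with reduced fibres, mapping to $X'$. Resolve it to obtain $f_2:X_2\to Y_2$ and $\rho:X_2\to X$.

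All $f_2$-exceptional divisors are $\rho$-exceptional. So is $K_{X_2/Y_2}-\rho^*K_{\mathcal F}$. Indeed, $f_2$ is generically smooth along each divisor not contracted by $\rho$. Among these divisors, $\rho$ ramifies only along vertical ones, where vector fields tangent to the fibres lift regularly.

Fix $A$ ample and $\varepsilon>0$. Choose a klt snc boundary $\Delta\sim_{\mathbb Q}\rho^*(N+\varepsilon A)$. For divisible $l$, the sheaf $\mathcal G=f_{2*}\mathcal O(l(K_{X_2/Y_2}+\Delta))$ is weakly positive [Fu]. That is, for $H$ ample on $Y_2$ and any $r$, some $S^{[rj]}\mathcal G\otimes H^j$ is generically globally generated.

Take $l$ large, and then $r$ large enough to absorb $f_2^*H$ into $rl\varepsilon\rho^*A$. We obtain sections of $rjl\,\rho^*(K_{\mathcal F}+N+2\varepsilon A)$. They are regular off the $\rho$-exceptional divisors, hence everywhere. Their moving part, divided by $rjl$, is a nef class $D'$ on a higher model, with
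$$D'\le K_{\mathcal F}+N+2\varepsilon A,\qquad D'^e\cdot F\ge\operatorname{vol}(K_F+N)-\varepsilon .$$
By (T3), $D'\le n(2-\deg_\gamma\mathcal C+2\varepsilon A\cdot\gamma)L'$. Restrict to a very general fibre and let $\varepsilon\to0$. ∎

**Proposition 7.** If $v\le c$ and $w(L')>Cv$, then $L'$ has a gap whose fibration has $K_F+N$ not big.

*Proof.* We have $\epsilon_n(L')\le v$. Let $\lambda$ be large. One of the intervals $[\lambda^{2j-1}v,\lambda^{2j}v]$, for $1\le j\le n+1$, contains no minimum. If $w(L')>\lambda^{2n+2}v$ and $v\le\lambda^{-2n-2}$, it is a gap with $b\le1$.

Lemmas 4–6 give $\operatorname{vol}(K_F+N)^{1/e}\le C/\lambda$, with $C$ independent of $\lambda$. Choose $\lambda>C/c_n$ and apply (T2). ∎

**Corollary 8.** Suppose $\Theta$ is not big. Choose a fibration $X\dashrightarrow Y$, allowing $Y$ to be a point, with $K_F+N$ not big and $\dim F>0$ minimal. Then $K_F+N$ is thin.

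*Proof.* Approximate $L_t=K_F+N+tA$ over $\mathbb C(Y)$. Then $v\to0$ as $t\to0$. A fibration supplied by Proposition 7 would be defined over $\mathbb C(Y)$, contradicting minimality. Hence $w(L_t)\le Cv$ by (1). ∎

## 5. The simple case

Call $(X,N)$ *simple* if $\Theta$ is not big, but $K_F+N$ is big for every fibration with $0<\dim F<n$. By Corollary 8, $\Theta$ is then thin.

**Proposition 9.** Suppose $(X,N)$ is simple and $q(X)=0$. Let $P$ be Cartier. Let $L\ge\Theta$ be a $\mathbb Q$-divisor with $L\pm P$ big and $\operatorname{vol}(L)\le c$. Then there are an integer $1\le d\le C$ and effective integral divisors $G,G'$ such that
$$dP\sim G-G',\qquad G\le CL,\qquad G'\le CL .$$

*Proof.* We may make $v$ as small as we wish in terms of $n$. By Proposition 7, (T4) and (1),
$$\epsilon_n(L')\ge cv,\qquad w(D)\le Cv\,(D\cdot\gamma)\quad\text{for psef }D.\tag{4}$$
We also claim that, for an effective integral divisor $R$,
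$$v\,(R\cdot\gamma)\le c\quad\Longrightarrow\quad\mathcal O(X\setminus R)=\mathbb C.\tag{5}$$
A nonconstant function on $X\setminus R$ gives a fibration from a log resolution $X''$ to a curve. One fibre is supported in the reduced divisor $R''$ formed by the preimage of $R$ and the exceptional divisors. The class $K_{X''}+N$ is psef and relatively big, so $K_{X''}+N+R''$ is big. By (T2) and (1),
$$c_n\le\operatorname{vol}(\Theta+R)\le\big(nv(2+R\cdot\gamma)\big)^n.$$
This proves (5).

**Step 1. An auxiliary variety.** Subscripts $1,2$ denote pullbacks from the factors of a product. Let
$$p:Z=\mathbb P(\mathcal O(P_1)\oplus\mathcal O(P_2))\to X\times X,\qquad m=\dim Z=2n+1 .$$
There are disjoint sections $Z_0,Z_\infty$, and a rational section $\tau$ of $P_1-P_2$ with divisor $Z_0-Z_\infty$. The group $\mathbb G_m$ acts by scaling $\tau$. There is also an involution $\iota(x,y,\tau)=(y,x,\tau^{-1})$. Put
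$$Z^\circ=Z\setminus(Z_0\cup Z_\infty),\qquad H=2L_1+2L_2+Z_0+Z_\infty .$$

For a movable class $\beta$ on $X$, let $\beta_1,\beta_2$ be its copies in the two slices of $X\times X$. Define $\tilde\beta$ on $Z$ to equal $\beta_1+\beta_2$ on pulled-back classes and to vanish on $Z_0$. It then vanishes on $Z_\infty$. Every effective divisor on $Z$ is linearly equivalent to a $\mathbb G_m$-invariant one, so $\tilde\beta$ is movable.

We have $H\cdot\tilde\gamma\le8$. Also $K_Z+Z_0+Z_\infty+N_1+N_2=\Theta_1+\Theta_2$. By (T1), subsheaves of $\Omega_Z$ have $\tilde\gamma$-degree at most $4$.

Choose nonzero $s_\pm\in H^0(k_0(L\pm P))$, and put
$$\phi=\frac{s_-(x)s_+(y)\,\tau^{k_0}}{s_+(x)s_-(y)\,\tau^{-k_0}} .$$
This is a ratio of two sections of $k_0(L_1+L_2+Z_0+Z_\infty)$. It defines a rational map $Z\dashrightarrow X'\times X'\times\mathbb P^1$ of degree $2k_0$. Let $Z'$ be the normalisation of the target in $\mathbb C(Z)$, and put
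$$M=L'_1+L'_2+\tfrac1{k_0}\phi^*\mathcal O(1).$$
Then $M$ is ample, $M^m\ge v^{2n}$, and $H-M_Z$ is $\mathbb Q$-linearly effective. Both $\mathbb G_m$ and $\iota$ preserve $(Z',M)$.

**Step 2. We show that $\epsilon_m(M)\le Cv$.** Let $0<s<\min(\epsilon_m(M),1/4)$ be rational. Since $v$ is small, it suffices to show $s\le Cv$.

We first bound the number of twisted cotangent tensors. Put $\mathcal V=\Omega_X\oplus\mathcal O_X^2$. We claim that, for large divisible $k$,
$$h^0\big(S^{4ks}\mathcal V\otimes\mathcal O(4kL)\big)\le Cs^{n+1}v^nk^m.\tag{6}$$
Let $\xi$ be the tautological class on $\mathbb P(\mathcal V)$, and let $\Xi$ be any ample Fujita approximation of $s\xi+L$. Form $\Xi_Y$ for the projection to $X$, choosing $Y$ to dominate $X'$.

Outside codimension two in $X$, the sheaf $\mathcal E_k$ embeds in $S^{ks}\mathcal V\otimes\mathcal O(kL)$. The latter has maximal $\gamma$-slope at most $4k$. By (2) and the negativity lemma, $\Xi_Y\cdot L'^{n-1}\le Cv^n$. By Siu's inequality, $Q=\Xi_Y+L'$ satisfies $Q^n\le Cv^n$.

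The positive numbers $a_j=\Xi^{n+1+j}\cdot Q^{n-j}$ form a log-concave sequence. The definition of $\Xi_Y$ gives $a_1\le a_0$. Hence
$$\Xi^m=a_n\le a_0\le s^{n+1}Q^n .$$
This bounds $\operatorname{vol}(s\xi+L)$ and proves (6).

For large divisible $k$, sections of $kM$, and hence of $kH$, generate $ks$-jets at a general point. Choose $r=\binom{ks+m}{m}$ eigenvectors of $\mathbb G_m$ in $H^0(kH)$ whose jets form a basis there. Let $V$ be their span and $\delta\ne0$ their jet determinant.

On $Z^\circ$, $\delta$ is a $\mathbb G_m$-eigensection of $D_1+D_2$, where
$$D=2rkL+\frac{rks}{m+1}K_X,\qquad D\cdot\gamma\le5rk .$$
So $\delta=\tau^ju$ for some integer $j$ and some section $u$ of $(D-jP)_1+(D+jP)_2$ on $X\times X$. Both $D\pm jP$ are effective, so each has degree at most $10rk$.

Let $\Sigma=\{x=y,\ \tau=1\}\simeq X$. The order of $\delta$ along $\Sigma$ equals the order of $u$ along the diagonal. Restricting $u$ to a very general slice and using (4), we get
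$$\operatorname{ord}_\Sigma\delta\le Cvrk.\tag{7}$$

The conormal bundle of $\Sigma$ is an extension of $\mathcal O_X$ by $\Omega_X$, and $H|_\Sigma=4L$. So the number of conditions for a section of $kH$ to vanish to order $4ks$ along $\Sigma$ is bounded by (6).

We have $r\ge(ks)^m/m!$. If $s/v$ exceeds a constant depending only on $n$, the number of conditions is therefore at most $r/2$. Computing $\delta$ in an adapted basis of $V$ then gives
$$\operatorname{ord}_\Sigma\delta\ge(r/2)\,4ks-rks=rks .$$
With (7), this proves $s\le Cv$.

**Step 3. A fibration with small fibres.** Let $\lambda$ be a large number depending only on $n$, to be fixed in Step 4. We choose the bound on $v$ afterwards.

By Step 2 and the pigeonhole principle, there is an interval $[a,b]$ containing no minimum of $M$, with
$$b=\lambda a\le1,\qquad \max(v,\epsilon_m(M))<a\le C(\lambda)v .$$
Let $e\ge1$ be the number of minima below $a$. If $e=m$, then $v^{2n}\le m!\,a^{2n+1}$, which fails for small $v$. So $[a,b]$ is a gap. Its fibration is preserved by $\mathbb G_m$ and $\iota$, and its fibres $W$ satisfy $w(M|_W)\le Ca$.

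A very general $W$ is not itself $\mathbb G_m$-stable. Otherwise its image $W'\subset X'\times X'$ has dimension $e-1$, and the Seshadri bound in (4) gives
$$(Ca)^e\ge M^e\cdot W\ge2(L_1'+L_2')^{e-1}\cdot W'\ge(cv)^{e-1}.$$
This again fails for small $v$.

Consequently the images $\overline W\subset X\times X$ are the leaves of a foliation $\mathcal W$ of rank $e$. Let $\mathcal S\subset\Omega_1\oplus\Omega_2$ be its saturated conormal sheaf. If $\mathcal C$ is the conormal sheaf on $Z$, then $\mathcal C/p^*\mathcal S$ embeds in $\Omega_{Z/X\times X}=\mathcal O(-Z_0-Z_\infty)$. Lemma 5 gives
$$\deg_{\gamma_1+\gamma_2}\mathcal S\ge\deg_{\tilde\gamma}\mathcal C\ge-C/b .$$
By (T1), subsheaves of $\Omega_1\oplus\Omega_2$ have $\gamma_i$-degree at most $2$. So for $i=1,2$,
$$\deg_{\gamma_i}\mathcal S\ge-h,\qquad h:=C/b\ge1,$$
with $C$ independent of $\lambda$.

**Step 4. We show that $e=2n$.** Since $vh\le C/\lambda$, we may assume that (5) applies to divisors of degree at most $4h+4$.

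This gives a rigidity principle. *If $\mathcal A\subset\Omega_1$ has $\deg_{\gamma_2}\mathcal A\ge-h-2$, then its general fibre $\mathcal A_{(x,y)}\subset\Omega_{X,x}$ is independent of $y$.* Indeed, on a general slice $\{x\}\times X$ its Plücker coordinates are sections of a line bundle of degree at most $h+2$. They are proportional by (5). The same holds with the factors exchanged.

The sheaf $\mathcal S\cap\Omega_1$ has both degrees at least $-h-2$, since its quotient in $\mathcal S$ embeds in $\Omega_2$. By rigidity, it is the pullback of some $\mathcal S_0\subset\Omega_X$ with $\deg_\gamma\mathcal S_0\ge-h-2$. It is the conormal space to the first projection of $\overline W$. So these projections are the fibres of a fibration of $X$.

The width of $L'$ on these fibres is at most $w(M|_W)\le Ca$. If their dimension $e'$ satisfies $0<e'<n$, Lemma 6 gives
$$\operatorname{vol}(K_F+N)^{1/e'}\le C/\lambda .$$
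Fix $\lambda$ so large that this contradicts simplicity and (T2). By the symmetry $\iota$, both projections have dimension $e'$, and $e'>0$ because $e>0$. Thus $\overline W$ dominates both factors, and $\mathcal S\cap\Omega_1=\mathcal S\cap\Omega_2=0$.

Suppose $\mathcal S\ne0$. Its two projections are injective. By rigidity, its general fibre is the graph of an isomorphism $\mathcal A_x\to\mathcal B_y$, for fixed saturated subsheaves $\mathcal A,\mathcal B\subset\Omega_X$.

On a general slice $\{x\}\times X$, consider the maps from $\mathcal S$ to $\mathcal A_x\otimes\mathcal O_X$ and to $\mathcal B$. Their degeneracy divisors have sum $R_x$ of degree at most $2h+2$. A basis of $\mathcal A_x$ therefore gives regular forms on $X\setminus R_x$ that frame $\mathcal B$ in codimension one.

For two general values of $x$, the transition matrix is constant by (5). Hence $\mathcal S$ has a rational frame
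$$\vartheta^i=\eta^i(x)+\omega^i(y).$$
Here the $\omega^i$ frame $\mathcal B$ in codimension one on $U=X\setminus R_{x_0}$, for a fixed general $x_0$, and $\mathcal O(U)=\mathbb C$.

We show that the $\omega^i$ are closed. For a vector $u=(u_1,u_2)$ in $\mathcal W$, integrability gives $i_ud\vartheta^i\in\mathcal S$. Its second component is $i_{u_2}d\omega^i$, and $u_2$ is arbitrary. So there are regular one-forms $\alpha^i_j$ on $U$ with
$$i_{u_2}d\omega^i=\sum_j\alpha^i_j(u_2)\omega^j,\qquad i_ud\vartheta^i=\sum_j\alpha^i_j(u_2)\vartheta^j .$$
Take a transcendence basis $t^l$ of the rational first integrals of $\mathcal W$, and write $dt^l=\sum g^l_i\vartheta^i$. Differentiating shows that the invertible matrix $g$ satisfies $dg=-g\alpha$ on a general leaf $\overline W$.

The differentials of its entries thus come from the second factor, so the entries are algebraic over $\mathbb C(X)$. They have no poles on the normalisation of $U$ in the field they generate: at a pole, $dg$ would have higher pole order than $g\alpha$. They are therefore integral over $\mathcal O(U)=\mathbb C$, hence constant. So $\alpha=0$ and $d\omega^i=0$.

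Since $q(X)=0$ and $U$ has no nonconstant units, the components of $X\setminus U$ have independent classes. The residue sequence gives $H^1(U,\mathbb C)=0$. So each $\omega^i$ has a primitive on $U$. This primitive is meromorphic on $X$, so it lies in $\mathcal O(U)=\mathbb C$. Then $\omega^i=0$, a contradiction. Hence $\mathcal S=0$ and $e=2n$.

**Step 5. Conclusion.** Now $2n$ minima of $M$ are at most $Cv$, while $M^m\ge v^{2n}$. By (T4), $\epsilon_1(M)\ge c$. Regard $W$ as a prime divisor on $Z$. Lemma 4(4) gives $W\le CH$. In particular, its degree $d$ over $X\times X$ satisfies $1\le d\le C$.

The effective divisors $G_0=W|_{Z_0}$ and $G_\infty=W|_{Z_\infty}$ on $X\times X$ satisfy
$$W\sim dZ_\infty+p^*G_0\sim dZ_0+p^*G_\infty .$$
Let $G,G'$ be their restrictions to a general $X\times\{y\}$. Then $G-G'\sim dP$. For every movable $\beta$ on $X$,
$$G\cdot\beta\le W\cdot\tilde\beta\le CH\cdot\tilde\beta=4CL\cdot\beta,$$
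and likewise for $G'$. ∎

**Proposition 10.** If $(X,N)$ is simple, every psef class in $\Lambda(\Theta)$ is num-effective.

*Proof.* By Lemma 1, the prime divisors dominated by $\Theta$ form a finite set $D_1,\dots,D_r$. Their cone is closed, so it suffices to treat rational classes.

*Case $q(X)=0$.* Let $P,\Xi\in\Lambda(\Theta)$ be rational, with $\pm P\le\Xi$ and $\Theta\preceq\Xi$. Choose $j$ with $jP$ Cartier and $\Theta\le j\Xi$. Since $\Xi$ is not big, Proposition 9 applies to $jP$ and $L=j\Xi+tA$ for all small $t>0$.

Only finitely many triples $(d,[G],[G'])$ occur. Letting $t\to0$, we obtain $djP\equiv G-G'$ with $G,G'\le Cj\Xi$.

So the $D_i$ span $\Lambda(\Theta)$, and they form a basis by Lemma 1. Write $P=P^+-P^-$ for the positive and negative parts in this basis. We have shown that $P^+\le C\Xi$, where we may take $C>1$ to be an integer depending only on $n$.

If $P$ is psef, take $\Xi=P+\varepsilon\Theta$ and let $\varepsilon\to0$. Then $P^+\le CP$, that is, $(1-1/C)P^+-P^-$ is psef. Iterating shows that $(1-1/C)^kP^+-P^-$ is psef for all $k$. So $-P^-$ is psef, and $P^-=0$.

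*Case $q(X)>0$.* We use generic vanishing, in the spirit of [BC]. Let $a:X\to\operatorname{Alb}X$ be the Albanese map and $H$ an ample divisor on its target. By simplicity, $\Theta$ is big over the image. Since $\Theta$ is psef, $\Theta+a^*H$ is big.

For small rational $\varepsilon>0$, we can therefore write $(1+\varepsilon)\Theta+\varepsilon a^*H\sim_{\mathbb Q}K_X+\Delta_\varepsilon$ with $\Delta_\varepsilon$ big and klt. By [BCHM], these pairs have a common minimal model over $\operatorname{Alb}X$. Their adjoint divisors are nef there by the cone theorem, since abelian varieties contain no rational curves.

Let $\varepsilon\to0$ and replace $X$ by a common resolution. We obtain a nef Cartier divisor $N'\preceq\Theta$ with $N'+a^*H$ big. The new $\Theta$ is still thin.

Let $P\in\Lambda(\Theta)$ be psef and Cartier, with a semipositive singular metric $h$. For $j,l\ge1$, put
$$\mathcal L_{j,l}=\mathcal O(K_X+jP+lN')\otimes\mathcal I(h^j).$$
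Nadel vanishing holds with a nef and big twist, by Kodaira's lemma and strong openness [GZ]. Apply it after base change by an isogeny $\varphi$. It gives $R^ia_*\mathcal L_{j,l}=0$ and
$$H^i(\varphi^*a_*\mathcal L_{j,l}\otimes H')=0\qquad(i>0,\ H'\text{ ample}).$$
So $a_*\mathcal L_{j,l}$ is a generic vanishing sheaf. If it is nonzero, some $\operatorname{Pic}^0$-twist of it has a section [Ha].

For fixed $j$, the function $\chi(\mathcal L_{j,l}\otimes a^*H^k)$ is a nonzero polynomial in $(l,k)$ of degree $n$. It equals $h^0$ for $l,k\ge1$. Hence $a_*\mathcal L_{j,l}\ne0$ for some $1\le l\le n+1$.

Thus $K_X+jP+lN'$ is num-effective and dominated by $\Theta$. It lies in the closed cone spanned by the finitely many primes dominated by $\Theta$. Divide by $j$ and let $j\to\infty$. ∎

## 6. Induction on dimension

Let $X$ be smooth and $N$ a nef $\mathbb Q$-divisor. Let $\mathcal D(X,N)$ be the convex cone spanned by the prime divisors $D$ such that
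$$D\preceq c_1(\mathcal S)+lN$$
for some $l\ge0$ and some subsheaf $\mathcal S\subset\Omega_X$, possibly zero.

Let $f:X\dashrightarrow Y$ be dominant, with $Y$ smooth and $f^*N_Y\preceq N$. Pulling back differential forms and saturating gives
$$f^*\mathcal D(Y,N_Y)\subset\mathcal D(X,N).\tag{8}$$

**Theorem 11.** Every psef class $P\in\Lambda(N)$ lies in the closure of $\mathcal D(X,N)$.

We use induction on $n=\dim X$, the case $n=0$ being trivial. We may scale $N$ to be Cartier. By (8), we may replace $X$ by a higher model.

**Lemma 12.** Assume Theorem 11 in dimensions less than $n$. Suppose $K_X+\frac12N$ is psef. Let $f:X\to Y$ be a fibration that is a morphism, with $0<\dim Y<n$ and $K_F+N$ thin. Then $P\equiv P'+E$, where $E$ is effective, $P'\in\Lambda(N)$ is psef, and $P'|_F\equiv0$.

*Proof.* By Lemma 1, finitely many prime divisors of $F$ are dominated by $K_F+N$. Let $D_1,\dots,D_r$ be the horizontal primes of $X$ below them. Choose $x_i\ge0$ with $P'=P-\sum x_iD_i$ psef and $\sum x_i$ maximal. Each subtracted prime is dominated by $N$, so $P'\in\Lambda(N)$. Suppose $P'|_F\not\equiv0$.

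Fix a sufficiently ample divisor $A$. Choose Cartier divisors $Q_k$ such that the classes $Q_k-kP'-A$ are ample and bounded. Let $\mathcal J_k=\mathcal J(\|Q_k\|)$. On a log resolution $\pi$, write its inverse image as $\mathcal O(-E_k)$.

The orders of $\mathcal J_k$ are at most the asymptotic orders of $Q_k$, hence at most those of $kP'$. So $k\pi^*P'-E_k$ is psef and lies in $\Lambda(\pi^*N)$. By induction, (T1) and Lemma 1, its restriction to the fibre is num-effective.

By the negativity lemma, there is therefore an effective $\mathbb R$-divisor $G_k\equiv kP'|_F$ on $F$ with $\pi^*G_k-E_k$ effective over $F$. Its support lies in our fixed finite set. So some component $D'$ has coefficient at least $\delta k$, where $\delta>0$ is independent of $k$. Passing to a subsequence, fix $D'$, lying over $D_i$.

Multiplier ideals are integrally closed, so $\mathcal O_F(-\lceil G_k\rceil)\subset\mathcal J_k|_F$. The divisors $\lceil G_k\rceil-G_k$ lie in a fixed bounded set and $A$ is sufficiently ample. Hence $K_F+Q_k-\lceil G_k\rceil$ has a section. We obtain a nonzero section $\sigma$ of $\mathcal O_F(K_F+Q_k)\otimes\mathcal J_k$ with $\operatorname{ord}_{D'}\sigma\ge\delta k$.

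Let $H$ be very ample on $Y$, and put $T_k=K_X+Q_k+nf^*H$. Nadel vanishing and Castelnuovo–Mumford regularity show that $f_*(\mathcal O(T_k)\otimes\mathcal J_k)$ is globally generated. Let $V_j\subset H^0(F,jT_k)$ be the span of $H^0(X,jT_k)$ over $\overline{\mathbb C(Y)}$. Then $\sigma\in V_1$.

Since $\dim V_j=O(j^{n-1})$, there is $j$ with $\dim V_j\ge2^{-n}R$, where $R=\dim V_{2j}$. Form the Wronskian of a basis of $V_{2j}$ consisting of global sections. By Lemma 2, it is regular in codimension one, with $p\le2Rj\,w(T_k|_F)$.

We may compute its order along $D_i$ after a finite extension of $\mathbb C(Y)$, which is unramified along horizontal divisors. A basis adapted to $\sigma^jV_j\subset V_{2j}$ gives
$$\operatorname{ord}_{D_i}\mathrm{Wr}\ge2^{-n}Rj\delta k-p .$$
Embed $\mathcal F^*$ in a sum of copies of a fixed ample line bundle $A'$. Take a nonzero coordinate of $\mathrm{Wr}$ and divide its divisor by $2Rjk$. This gives
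$$(2^{-n-1}\delta-\eta_k)D_i\le T_k/k+\eta_kA',\qquad \eta_k=w(T_k|_F)/k .$$
As $k\to\infty$, we have $T_k/k\to P'$, and $\eta_k\to0$ by thinness. So $P'-2^{-n-1}\delta D_i$ is psef, contradicting maximality. ∎

**Lemma 13.** Let $f:X\dashrightarrow Y$ be a fibration with $0<\dim Y<n$. Suppose $N|_F$ is thin and $P|_F\equiv0$. Then on a suitable smooth model $Y$ there are a nef Cartier divisor $N_Y$ and a psef class $G\in\Lambda(N_Y)$ such that
$$f^*N_Y\preceq N,\qquad P\equiv f^*G+E,\quad E\text{ effective}.$$

*Proof.* Take the flat family $\bar f:\bar X\to Y$ of fibres $W\subset X$. Let $e=\dim W$, let $\nu$ be the numerical dimension of $N|_W$, and let $A$ be ample on $X$. Put
$$N_Y=\bar f_*(N^{\nu+1}\cdot A^{e-\nu}).$$
This class is nef. For small $t>0$, expanding the definition gives $(N+tA)_Y\ge\varepsilon N_Y$, with $\varepsilon>0$ independent of $t$. With $A'$ as in the preceding proof, Lemma 3 gives
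$$\varepsilon f^*N_Y\le(e+1)\big(N+tA+w((N+tA)|_W)A'\big).$$
Letting $t\to0$ proves $f^*N_Y\preceq N$.

Resolve $\bar X$, obtaining $\rho:X''\to X$ and $h:X''\to Y$. By flatness, $h$-exceptional divisors are $\rho$-exceptional. Let $Q$ be the positive part of the divisorial Zariski decomposition of $\rho^*P$ [Na]. Then $Q\in\Lambda(\rho^*N)$, and $Q$ is numerically trivial on the general fibre.

Let $\Gamma\subset Y$ be a very general complete intersection curve. Let $S\subset h^{-1}(\Gamma)$ be a very general complete intersection surface. The non-nef locus of $Q$ is a countable union of subvarieties of codimension at least two, so $Q|_S$ is nef. By the Hodge index theorem, $Q|_S$ is a multiple of the fibre class. By Lefschetz, the same holds on $h^{-1}(\Gamma)$.

Let $Y^0$ be the open set over which $h$ is smooth. The class of $Q$ in $H^0(Y^0,R^2h_*\mathbb R)$ is zero. Its class in $H^1(Y^0,R^1h_*\mathbb R)$ vanishes on $\Gamma\cap Y^0$. It therefore vanishes, because $\pi_1(\Gamma\cap Y^0)\to\pi_1(Y^0)$ is surjective.

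By Leray, $Q$ is a pullback over $Y^0$. By the projection formula, it is the pullback of a divisor class. So $Q$ is numerically equivalent to a vertical $\mathbb R$-divisor. Zariski's lemma on $S$ now gives $Q\equiv h^*G+V$, with $V$ exceptional for $h$. Pushing forward by $\rho$ gives $P\equiv f^*G+E$.

Finally, the map $\psi(\alpha)=h_*(\alpha\cdot N^\nu\cdot A^{e-\nu})$ preserves rationality and pseudoeffectivity. It satisfies $\psi(N)=N_Y$ and $\psi(Q)=(N^\nu\cdot A^{e-\nu}\cdot W)\,G$. So $G$ is psef and lies in $\Lambda(N_Y)$. ∎

*Proof of Theorem 11.* In Lemmas 12 and 13, the divisor $E$ is dominated by $N$, so it lies in $\mathcal D(X,N)$. Hence whenever Lemma 13 applies, we conclude by induction and (8).

Suppose $K_X+2nN$ is not psef. By (T5), an $N$-trivial curve passes through a very general point. The nef reduction theorem [B+] gives a fibration with $\dim F>0$ and $N|_F\equiv0$. Then $P|_F\equiv0$. Either $P\equiv0$, or Lemma 13 applies.

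Otherwise, scale $N$ so that $K_X+\frac12N$ is psef. By (T1), $\mathcal D(X,N)$ is spanned by the primes dominated by $\Theta=K_X+N$. If $\Theta$ is big, the theorem is clear.

If $\Theta$ is not big, take the fibration of Corollary 8. When its base is a point, $(X,N)$ is simple, and Proposition 10 applies because $N\preceq\Theta$. Otherwise, resolve the fibration and apply Lemmas 12 and 13. ∎

## 7. Proofs of the main results

### Theorem B and Corollary C

Take a log resolution $\pi:\tilde X\to X$ on which $\mathbf M$ descends, and put $N=\pi^*(K_X+B+\mathbf M_X)$. There are an snc boundary $\tilde B$ and an effective exceptional divisor $E$ with
$$K_{\tilde X}+\tilde B+\mathbf M_{\tilde X}=N+E .$$
By (T1), every generator of $\mathcal D=\mathcal D(\tilde X,N)$ is dominated by $N+E$.

Choose a finite sum $H$ of generators whose class lies in the relative interior of $\mathcal D$. Write $H=H'+H''$, where $H''$ is the exceptional part. For small rational $\varepsilon>0$, the class $N+E-\varepsilon H'$ is psef.

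If $A$ is ample on $X$, every effective divisor $\mathbb Q$-linearly equivalent to $N+t\pi^*A+E$ contains $E$. Since $H'$ and $E$ have no common component, $N-\varepsilon H'$ is psef. It lies in $\Lambda(N)$, hence in $\overline{\mathcal D}$ by Theorem 11.

Adding $\varepsilon H$ gives $N+\varepsilon H''\in\mathcal D$. So $N+\varepsilon H''\equiv D$ for an effective $\mathbb Q$-divisor $D$. By the negativity lemma, $D-\varepsilon H''$ is effective. Thus $N$ is num-effective.

If $X$ is $\mathbb Q$-factorial, this descends to $X$ by the negativity lemma. If $X$ has rational singularities, it descends because $\operatorname{Pic}^0X=\operatorname{Pic}^0\tilde X$. This proves Theorem B.

For Corollary C, take a minimal model by [O5]. On a common resolution, the original adjoint divisor is the pullback of the nef one plus an effective divisor. Apply Theorem B and descend as above. ∎

### Theorem A

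Following Müller [Mü], we reduce to finding invariant sections on a rationally connected fibre. Torus quotients are also used for this purpose in [O3] and [O4].

**Lemma 14.** Let $(F,\Delta)$ be a rationally connected klt pair with $N=-(K_F+\Delta)$ nef. If a torus $T$ acts on the pair, then $H^0(F,mN)^T\ne0$ for some $m>0$, with the natural linearisation.

*Proof.* If the action is trivial, apply Theorem B with nef part $2N$, and use $q(F)=0$.

Otherwise, assume the action is faithful and choose $\mathbb G_m\subset T$. Choose an ample $T$-linearised bundle $A$ whose $\mathbb G_m$-weights at fixed points are all nonzero. For small rational $t>0$, the weights of $N+tA$ at fixed points are nonzero and have constant signs. So its stable and semistable loci for $\mathbb G_m$ equal one $T$-stable open set $U$, independent of $t$.

This set is nonempty. On an equivariant log resolution, the tangent weights $a_i$ at one end of a general orbit are nonnegative and not all zero. The pullback of $K_F+\Delta$ has local generator $\prod z_i^{-d_i}\,dz_1\wedge\dots\wedge dz_{\dim F}$, with all $d_i<1$. Its weight is $\sum(1-d_i)a_i>0$. At the other end the weight is negative. So the general orbit is stable.

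The quotient $Y=U/\mathbb G_m$ is normal, projective and rationally connected. By Luna's slice theorem, it is locally the quotient of a slice by a finite cyclic group. Contraction with the generating vector field therefore identifies $(K_F+\Delta)|_U$, equivariantly, with the pullback of $K_Y+\Delta_Y$ for a klt pair $(Y,\Delta_Y)$.

The bundles $N+tA$ descend to ample $\mathbb Q$-divisors, so $-(K_Y+\Delta_Y)$ is nef. Induction on dimension gives a nonzero $T$-invariant section $s$ of some $mN|_U$.

Choose a nonzero $\mathbb G_m$-invariant section $s'$ of a multiple of $N+tA$. Each $s^js'$ is an invariant section of an ample bundle over its semistable locus $U$. Such sections extend to the normal variety $F$. Since this holds for all $j$, the section $s$ has no poles. ∎

*Proof of Theorem A.* By [MW], after a finite quasi-étale cover, $(X,\Delta)$ is a locally constant fibration over a klt variety $Y$ with $K_Y\equiv0$. Its fibre $(F,\Delta_F)$ is rationally connected and klt. By taking norms, it suffices to find a section on this cover. We have $K_Y\sim_{\mathbb Q}0$ by [Na].

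The monodromy $\pi_1(Y)\to\operatorname{Aut}(F,\Delta_F)$ preserves an ample class, and $q(F)=0$. Its Zariski closure $G$ is therefore a linear algebraic group.

By [GGK], $Y$ has a finite quasi-étale cover $Y_1\times Y_2$, where $Y_1$ is abelian and every linear representation of $\pi_1(Y_2)$ has finite image. Hence $G^0$ is commutative. It is the product of a torus $T$ and a unipotent group.

Lemma 14 gives a nonzero space of $T$-invariant sections of some $-m(K_F+\Delta_F)$. The unipotent group fixes a nonzero vector in this space. The product of its translates under $G/G^0$ is $G$-invariant. It defines a nonzero section of a multiple of $-(K_{X/Y}+\Delta)\sim_{\mathbb Q}-(K_X+\Delta)$. ∎

### Corollary D

We first prove the following by induction on $n$. If $L$ is strictly nef and Cartier on a normal $n$-fold $X$, and $\tilde X\to X$ is a resolution, then $\Theta=K_{\tilde X}+4nL$ is big. This is clear for $n=1$.

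By (T5), $K_{\tilde X}+2nL$ is psef. Theorem 11, with $P=N=L$, gives a nonexceptional prime divisor $S\preceq\Theta$. We may assume that $S$ is smooth.

As in [Liu, §3], pass to a relative model. Over $X$, the divisor $S$ is $\mathbb Q$-linearly equivalent to a klt boundary. So $(\tilde X,S)$ has a minimal model over $X$ by [BCHM], and $S$ is not contracted.

On this model $\Xi=K+S+4nL$ is nef, by the bound on lengths of extremal rays. Adjunction and induction show that $\Xi|_S$ is big. Since $\Xi\ge S$, we get $\Xi^n\ge\Xi^{n-1}\cdot S>0$. So $\Theta+S$ is big, and hence so is $\Theta$.

Now let $(X,\Delta)$ be klt. The divisor $K_X+\Delta+tL$ is nef for $t\ge2n$ and big for $t=4n$. It is therefore big and strictly nef for $t>2n$. For rational $t$, the basepoint-free theorem makes it semiample, hence ample. Real $t$ follows by convexity. ∎

## References

- [AI] F. Ambro, A. Ito, *Successive minima of line bundles*, Adv. Math. 365 (2020).
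- [AK] D. Abramovich, K. Karu, *Weak semistable reduction in characteristic 0*, Invent. Math. 139 (2000).
- [Ba] F. Ballaÿ, *Lower bounds for Seshadri constants via successive minima of line bundles*, J. Algebraic Geom. 32 (2023).
- [B+] T. Bauer et al., *A reduction map for nef line bundles*, in Complex Geometry, Springer, 2002.
- [BC] C. Birkar, J. A. Chen, *Varieties fibred over abelian varieties with fibres of log general type*, Adv. Math. 270 (2015).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).
- [BZ] C. Birkar, D.-Q. Zhang, *Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs*, Publ. Math. IHÉS 123 (2016).
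- [CP] F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019).
- [DPS] J.-P. Demailly, T. Peternell, M. Schneider, *Compact complex manifolds with numerically effective tangent bundles*, J. Algebraic Geom. 3 (1994).
- [EKL] L. Ein, O. Küchle, R. Lazarsfeld, *Local positivity of ample line bundles*, J. Differential Geom. 42 (1995).
- [Fu] O. Fujino, *Notes on the weak positivity theorems*, Adv. Stud. Pure Math. 75 (2017).
- [GGK] D. Greb, H. Guenancia, S. Kebekus, *Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups*, Geom. Topol. 23 (2019).
- [GKP] D. Greb, S. Kebekus, T. Peternell, *Movable curves and semistable sheaves*, IMRN (2016).
- [GZ] Q. Guan, X. Zhou, *A proof of Demailly's strong openness conjecture*, Ann. of Math. 182 (2015).
- [Ha] C. Hacon, *A derived category approach to generic vanishing*, J. Reine Angew. Math. 575 (2004).
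- [HK] J.-M. Hwang, J. Keum, *Seshadri-exceptional foliations*, Math. Ann. 325 (2003).
- [HL] J. Han, W. Liu, *On numerical nonvanishing for generalized log canonical pairs*, Doc. Math. 25 (2020).
- [La] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.
- [Liu] H. Liu, *On the log version of Serrano's conjecture*, arXiv preprint, February 2023.
- [LMPTX] V. Lazić, S. Matsumura, T. Peternell, N. Tsakanikas, Z. Xie, *The Nonvanishing problem for varieties with nef anticanonical bundle*, Doc. Math. 28 (2023).
- [LP] V. Lazić, T. Peternell, *Abundance for varieties with many differential forms*, Épijournal Géom. Algébrique 2 (2018).
- [Mü] N. Müller, *Two non-vanishing results concerning the anti-canonical bundle*, arXiv:2305.19109.
- [MW] S. Matsumura, J. Wang, *Structure theorem for projective klt pairs with nef anti-canonical divisor*, J. Eur. Math. Soc.; arXiv:2105.14308.
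- [Na] N. Nakayama, *Zariski-decomposition and Abundance*, MSJ Memoirs 14, 2004.
- [Ou] W. Ou, *On generic nefness of tangent sheaves*, Math. Z. 304 (2023).

The following are 2026 preprints by OpenAI, available at github.com/openai/math.

- [O1] *Log abundance in characteristic zero*.
- [O2] *Numerical semiampleness of nef adjoint divisors*.
- [O3] *Anticanonical nonvanishing from smooth semipositivity*.
- [O4] *Bounded anticanonical metrics on klt pairs and torus quotients*.
- [O5] *Minimal models and Mori fibre spaces for generalized log canonical Q-pairs*.
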